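# The theorems of Lebesgue and Dahlberg fail for every non-real elliptic operator with constant coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a strongly elliptic second-order operator with constant complex coefficients that is not a multiple of a real operator. We construct a rectifiable Jordan domain in which the classical Dirichlet problem for $L$ is unsolvable, and a Lipschitz domain in which the $L^2$ Dirichlet problem is unsolvable. For an explicit class of operators, including $\partial_1^2+e^{2\pi i/3}\partial_2^2$, we construct a single Lipschitz domain in which the classical problem, the Agmon–Miranda maximum principle and the $L^p$ problem for every $p$ all fail. The constructions work in every dimension $n\ge2$.

## 1. Introduction

Let $L=\operatorname{div}A\nabla$ on $\mathbb R^n$, $n\geq 2$, where $A$ is a constant complex symmetric matrix. We assume that $\operatorname{Re}A$ is positive definite, possibly after multiplying $A$ by a scalar. The set $\{A\xi\cdot\xi:\xi\in\mathbb R^n\}$ is then a sector. We denote its opening angle by $2\omega\in[0,\pi)$. Thus $\omega=0$ exactly when $L$ is a multiple of a real operator. The model case is $\partial_1^2+e^{2i\omega}\partial_2^2$.

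A bounded domain $\Omega$ is *$L$-regular* if every $f\in C(\partial\Omega)$ extends to a solution $u\in C(\overline\Omega)$ of $Lu=0$. Put
$$u^*(x)=\sup\{|u(y)|:y\in\Omega,\ |y-x|<2\operatorname{dist}(y,\partial\Omega)\},\qquad x\in\partial\Omega.$$
For a Lipschitz domain, $(D_p)$ is the statement that every $f\in L^p(\partial\Omega)$ is the a.e. nontangential limit of a solution with $u^*\in L^p(\partial\Omega)$. This does not depend on the aperture used to define $u^*$.

### Previous results

- For $\omega=0$, Lebesgue [Le] proved that every bounded simply connected plane domain is regular. Dahlberg [Da] proved $(D_p)$ for $p\ge2$ in every Lipschitz domain.
- For real *symmetric* systems, $(D_2)$ holds in all Lipschitz domains [DKV, Ga]. Dahlberg and Kenig [DK] obtained the maximum principle in three-dimensional Lipschitz domains. Our $L$ is a real $2\times2$ system, but a nonsymmetric one.
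- Verchota and Vogel [VV1, VV2] showed that $(D_2)$ fails for some nonsymmetric systems. They also proved that a plane Lipschitz domain bounded by finitely many $C^1$ arcs is $L$-regular for every $L$ [VV1, Theorem 7.4].
- In a plane Lipschitz domain, $(D_p)$ holds for large $p$ if $\operatorname{Im}A$ is small enough in terms of the domain [Ba].
- In high dimensions, some complex operators have finite-energy solutions that are unbounded at the vertex of a cone [MNP]. This cannot happen in the plane.

Bagapsh, Fedorovskiy and Mazalov [BFM, Problem 1 and §1] discuss the regularity problem, which arises in uniform approximation by solutions. They note that for strongly elliptic $L$ the known results are far from covering Jordan domains. As far as I know, the following questions were open.

1. Does Lebesgue's theorem hold for strongly elliptic operators with $\omega>0$?
2. Is at least every plane Lipschitz domain $L$-regular? Does it satisfy $(D_p)$ for some $p$?
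3. For which $L$ does Dahlberg's theorem hold?

### New results

We answer all three.

**Theorem 1.** *Let $n\ge2$ and $\omega>0$. There is a bounded Lipschitz domain $\Omega$, with boundary $C^\infty$ except at one point, and a function $f$ on $\partial\Omega$, such that no solution of $Lu=0$ with $u^*\in L^1(\partial\Omega)$ has nontangential limit $f$ a.e. Moreover:*

*(a) If $\tan^2\omega<2$, then $f\in L^{p_0}(\partial\Omega)$, where*
$$p_0=\frac4{2-\tan^2\omega}>2.$$
*So $(D_p)$ fails for $1\le p\le p_0$.*

*(b) If $\tan^2\omega\ge2$, then $f$ is continuous. So $\Omega$ is not $L$-regular, and $(D_p)$ fails for all $1\le p\le\infty$. Also, no estimate $\|u\|_{L^\infty(\Omega)}\le C\|u\|_{L^\infty(\partial\Omega)}$ holds for the variational solutions with smooth boundary data.*

**Theorem 2.** *Let $n\ge2$ and $\omega>0$. There is a bounded domain $\Omega$ which is not $L$-regular and has the following properties. Its closure is homeomorphic to a closed ball. Its boundary has finite area and is $C^\infty$ except at one point, where $\Omega$ has a supporting hyperplane. For $n=2$ it is a Jordan domain with rectifiable boundary.*

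The domain in Theorem 2 has an exterior ball at each boundary point, so it is regular for the Laplacian.

**Corollary 3.** *$(D_2)$ holds in all bounded Lipschitz domains of $\mathbb R^n$ if and only if $L$ is a multiple of a real operator. For $n=2$, the same condition is necessary and sufficient for all rectifiable Jordan domains to be $L$-regular.*

The exponent $p_0$ and the threshold $\tan^2\omega=2$ are not claimed to be optimal.

### Method

Our method has a parallel in the *essential coercivity* of Arendt and Chalendar [AC]: test a form only along weakly null sequences, where its compact part is invisible. We study the second variation of
$$J(\Omega)=\int_{\partial\Omega}\Psi(\theta,|k|)\,d\sigma$$
with respect to the domain. Here $k$ is the complex density of $L$-harmonic measure and $\theta$ is the inclination of the boundary.

We test along corrugations $N^{-1}\varphi(Ns)$, which are weakly null in $H^1$. In the limit the nonlocal part of the variation disappears, leaving an explicit local expression $\mathcal G\Psi$. For $\omega>0$ we find weights with $\mathcal G\Psi>0$. This essential positivity lets us increase $J$ by a fixed factor, however complicated the domain has already become.

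Refining flat pieces at separated scales, and letting the modified pieces accumulate at a point, is also the scheme of Colbrook and Sadeghi's counterexample to Kenig's spectral radius conjecture [CS]; see also [CWS]. Mazalov [Ma] used a lacunary Lipschitz boundary for the operator $\bar\partial^2$, which is not strongly elliptic. The weight $\Psi$ is a Bellman function in the sense of Burkholder's method.

## 2. Preliminaries

The statements are invariant under real linear changes of variables and under multiplication of $L$ by a scalar. Diagonalising $\operatorname{Re}A$ and $\operatorname{Im}A$ simultaneously, we may assume
$$L=e^{-i\omega}\partial_1^2+e^{i\omega}\partial_2^2+\sum_{j\ge3}e^{i\omega_j}\partial_j^2,\qquad |\omega_j|\le\omega,\quad 0<\omega<\pi/2 .$$

For an angle $\theta$, let $s,t$ be the coordinates along $(\cos\theta,\sin\theta)$ and $(-\sin\theta,\cos\theta)$ in the $(x_1,x_2)$-plane. Put $y=(s,x_3,\dots,x_n)$. On functions of $(s,t)$,
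$$L=\bar a\,\partial_s^2+2\beta\,\partial_s\partial_t+a\,\partial_t^2,\qquad a=\cos\omega+i\sin\omega\cos2\theta,\quad\beta=i\sin\omega\sin2\theta .$$
We write $A_\theta$ for the corresponding $2\times2$ matrix. Note that $|a|^2-\beta^2=1$ and $\cos\omega\le|a|\le1$. Define
$$h=\frac1a,\qquad g=-\frac\beta a=\frac{a'}{2a}.$$
From $a''=-2(a-\bar a)$ and $h^2+g^2=\bar a/a$ we get
$$g'=h^2-g^2-1.\tag{1}$$

We use the Lax–Milgram lemma and standard Schauder theory for strongly elliptic systems [ADN], [GM, Chapter 5]. Weak solutions with smooth data are smooth up to smooth parts of the boundary. Moreover, let $U$ be the region above a smooth graph, and let $B_1\subset B_2$ be concentric balls of radii $1$ and $2$. If $\operatorname{div}(A\nabla v+F)=F_0$ in $U\cap B_2$ and $v=v_0$ on $\partial U\cap B_2$, then
$$\|\nabla v\|_{C^{1/4}(U\cap B_1)}\le C\big(\|\nabla v\|_{L^2(U\cap B_2)}+\|F\|_{C^{1/4}}+\|F_0\|_\infty+\|v_0\|_{C^2}\big).\tag{2}$$

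Fix a smooth bounded convex domain $\Omega_0\subset\{x_2>0\}$ that coincides with this half-space in $B(0,2)$. Fix a closed ball $B\subset\Omega_0\setminus\overline{B(0,2)}$ and a smooth function $\rho$ supported in $B$ with $\int\rho=1$.

A smooth domain $\Omega$ is *admissible* if $B\subset\Omega\subset\Omega_0$. For such a domain define $G$ and $k$ by
$$G\in H_0^1(\Omega),\qquad LG=\rho,\qquad k=\nu\cdot A\nabla G\ \text{ on }\partial\Omega,$$
where $\nu$ is the outer normal. Then $\|G\|_{H^1}\le C_0$, with $C_0$ independent of $\Omega$.

A *face of angle $\theta$* is a nondegenerate closed box $Q\subset\partial\Omega$ with sides parallel to the $y$-axes, near which $\Omega$ coincides with $\{t>0\}$. Here the coordinates are translated so that $t=0$ on $Q$.

The function $k$ cannot vanish identically on a face. Otherwise the zero extension of $G$ would solve $LG=0$ across the face. By analyticity $G$ would vanish in the connected set $\Omega\setminus B$, giving $\int\rho=0$.

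## 3. A periodic corrugation

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\langle\cdot\rangle$ denote the mean over a period. Fix $\kappa\in C_c^\infty([0,1))$ with $\kappa=1$ on $[0,1/2]$.

**Lemma 4.** *Let $\varphi\in C^\infty(\mathbb T)$ be real and small in $C^{1,1/4}$. There is a smooth solution $W=t+Z(s,t)$ of $LW=0$ in $\{t>\varphi(s)\}$ that vanishes on the boundary. The function $Z$ is bounded and periodic in $s$, and $|\nabla Z|\le Ce^{-ct}$. The normalised flux*
$$K(s)=a^{-1}(-\varphi'(s),1)\cdot A_\theta\nabla W(s,\varphi(s))$$
*satisfies $\langle K\rangle=1$. The map $\varphi\mapsto K$ is continuous from $C^{1,1/4}$ to $C^0$, uniformly in $\theta$. For $\varphi=\varphi_\varepsilon:=\varepsilon(2+\sin s)$,*
$$K=1+\varepsilon(g\cos s+h\sin s)+O(\varepsilon^2)\tag{3}$$
*uniformly in $s$ and $\theta$.*

*Proof.* Let $\Sigma=\mathbb T\times(0,\infty)$. Let $Y$ be the Banach space of vector fields in $L^2(\Sigma)$ with finite $C^{1/4}(\overline\Sigma)$ norm. For $F\in Y$, Lax–Milgram gives a unique weak solution of
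$$\operatorname{div}(A_\theta\nabla z+F)=0,\qquad z|_{t=0}=0,\qquad\nabla z\in L^2(\Sigma).$$
By (2), the map $S:F\mapsto\nabla z$ is bounded on $Y$, uniformly in $\theta$.

The map $\Phi(s,t)=(s,t+\varphi(s)\kappa(t))$ takes $\Sigma$ onto $\{t>\varphi\}$. It pulls $A_\theta$ back to
$$(\det D\Phi)\,D\Phi^{-1}A_\theta D\Phi^{-T}=A_\theta+B_\varphi .$$
Here $B_\varphi$ is supported in $\{t\le1\}$ and vanishes for $\varphi=0$. It depends analytically on $\varphi\in C^{1,1/4}$, with values in $C^{1/4}$.

Write $W\circ\Phi=t+z$. The equation for $W$ becomes
$$\nabla z=SB_\varphi\big((0,1)+\nabla z\big).$$
A Neumann series solves this, and $\nabla z\in Y$ depends analytically on $\varphi$, with bounds uniform in $\theta$. Since $W$ vanishes on the boundary,
$$K=\big(1-2\beta\varphi'/a+\bar a\varphi'^2/a\big)\big(1+\partial_tz(s,0)\big).\tag{4}$$
This proves the continuity statement.

For $t\ge1$ we have $Z=z$. As $\nabla z\in L^2$, its Fourier series there contains only the modes
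$$e^{ijs-\mu_jt},\qquad\mu_j=(|j|+i\beta j)/a,\qquad j\in\mathbb Z.$$
Since $\operatorname{Re}\mu_j\ge c|j|$, the bounds on $Z$ follow. The divergence theorem over one period then gives $\langle K\rangle=1$.

For $\varphi=\varphi_\varepsilon$, write $z=\varepsilon z_1+O(\varepsilon^2)$. Differentiating the equation at $\varepsilon=0$ shows that $Z_1=z_1-(2+\sin s)\kappa(t)$ solves $LZ_1=0$ in $\Sigma$. It has finite energy and boundary values $-(2+\sin s)$. The formula for $\mu_{\pm1}$ gives
$$\partial_tz_1(s,0)=\partial_tZ_1(s,0)=(\beta\cos s+\sin s)/a .$$
Inserting this in (4) proves (3). ∎

Put $\ell=(1+\varphi'^2)^{1/2}$. For a smooth weight $\Psi(\theta,r)$, $r>0$, define
$$T_\varphi\Psi(\theta,r)=\Big\langle\Psi\big(\theta+\arctan\varphi',\ r|K|/\ell\big)\,\ell\Big\rangle .$$
For $\varphi=\varphi_\varepsilon$ we have $\arctan\varphi'=\varphi'+O(\varepsilon^3)$ and
$$|K|/\ell=1+\operatorname{Re}(K-1)+\tfrac12(\operatorname{Im}K)^2-\tfrac12\varphi'^2+O(\varepsilon^3).$$
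Since $\langle K-1\rangle=0$ exactly, the second-order term of $K$ is not needed. Taylor's formula and (3) give
$$T_{\varphi_\varepsilon}\Psi=\Psi+\tfrac14\varepsilon^2\,\mathcal G\Psi+O(\varepsilon^3),\tag{5}$$
where
$$\begin{aligned}\mathcal G\Psi={}&\Psi+\Psi_{\theta\theta}+2(\operatorname{Re}g)\,r\Psi_{\theta r}+\big((\operatorname{Re}g)^2+(\operatorname{Re}h)^2\big)r^2\Psi_{rr}\\&+\big((\operatorname{Im}g)^2+(\operatorname{Im}h)^2-1\big)r\Psi_r .\end{aligned}$$
If $\partial_\theta^i(r\partial_r)^j\Psi=O(r^q)$ for $i+j\le3$, the error in (5) is $O(\varepsilon^3r^q)$ uniformly.

For real $q$ we have $\mathcal G(b(\theta)r^q)=r^q\mathcal L_qb$, where
$$\mathcal L_qb=b''+2q(\operatorname{Re}g)b'+V_qb,$$
$$V_q=1-q+q(q-1)\big((\operatorname{Re}g)^2+(\operatorname{Re}h)^2\big)+q\big((\operatorname{Im}g)^2+(\operatorname{Im}h)^2\big).$$
Because $2\operatorname{Re}g=(\log|a|)'$, the substitution $b=|a|^{-q/2}\chi$ removes the first-order term. It replaces $V_q$ by $V_q-q\operatorname{Re}g'-q^2(\operatorname{Re}g)^2$. By (1), all terms containing $g$ cancel, and we obtain
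$$\mathcal L_q\big(|a|^{-q/2}\chi\big)=|a|^{-q/2}\big(\chi''+(1+P_q)\chi\big),\qquad P_q=q(q-2)(\operatorname{Re}h)^2+2q(\operatorname{Im}h)^2 .\tag{6}$$

## 4. Two weights with positive second variation

Put
$$q_0=\max\Big\{1,\ \frac4{2+\tan^2\omega}\Big\}<2 .$$
Its dual exponent is $p_0$ if $\tan^2\omega<2$, and $\infty$ otherwise.

**Lemma 5.** *Let $q_0\le q\le2$. There are an interval $I=(-\theta_0,\theta_0)$ with $\theta_0<\pi/2$ and a smooth real function $b$ such that:*

- *$b>0$ in $I$;*
- *$b\le0$ on $I'\setminus I$, for some neighbourhood $I'$ of $\overline I$;*
- *$\mathcal L_qb>0$ on $\overline I$.*

*Proof.* For $c>0$ and real $d$, the mean of $(c+id\cos2\theta)^{-1}$ is $(c^2+d^2)^{-1/2}$. This identity and its derivative in $c$ give $\langle h\rangle=1$ and $\langle h^2\rangle=\cos\omega$. Also $|h|^2=\operatorname{Re}h/\cos\omega$, so $\langle|h|^2\rangle=1/\cos\omega$. Since $P_q=\frac{q^2}2|h|^2+\frac{q(q-4)}2\operatorname{Re}(h^2)$,
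$$\langle P_q\rangle=\tfrac12q\cos\omega\,\big(q(2+\tan^2\omega)-4\big)\ge0 .$$

The function $P_q$ has period $\pi/2$, so it is orthogonal to $\cos2\theta$. For $\chi=\cos\theta$ we therefore get
$$\int_{-\pi/2}^{\pi/2}\big(\chi'^2-(1+P_q)\chi^2\big)\,d\theta=-\frac\pi2\langle P_q\rangle\le0 .$$

Suppose the lowest Dirichlet eigenvalue of $-d^2/d\theta^2-1-P_q$ on $(-\pi/2,\pi/2)$ were nonnegative. Then $\cos\theta$ would be an eigenfunction with eigenvalue $0$, forcing $P_q\equiv0$. But $P_q(\pi/4)<0$ for $q<2$, and $\langle P_2\rangle>0$. So the eigenvalue is negative.

The lowest eigenvalue remains negative, say equal to $-\Lambda$, on $I=(-\theta_0,\theta_0)$ for some $\theta_0<\pi/2$. Let $\chi$ be its positive eigenfunction, continued as a solution of the differential equation. Put $b_0=|a|^{-q/2}\chi$. By (6), $\mathcal L_qb_0=\Lambda b_0$, and $b_0$ has simple zeros at $\pm\theta_0$.

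Take $b=b_0+\delta b_0^2$. Then
$$\mathcal L_qb=\Lambda b_0+2\delta b_0'^2+\delta(2\Lambda-V_q)b_0^2 ,$$
which is positive on $\overline I$ for small $\delta>0$. Near $\overline I$, the function $b$ has the same sign as $b_0$. ∎

Each of the following weights comes with an exponent $q$ and an open set $\mathcal U$ of pairs $(\theta,r)$.

**Weight A.** For $q\in[q_0,2]$, let $\Psi=b(\theta)r^q$ and $\mathcal U=I\times(0,\infty)$.

**Weight B.** Let $q=1$, and let $R>0$ be a parameter. Choose a smooth nondecreasing function $H_0\le1$, with $H_0'$ compactly supported and
$$H_0(0)=0,\qquad H_0'(0)>0,\qquad H_0''(0)>0.$$
Put $H(X)=H_0(\delta X)$, with $\delta>0$ fixed below, and
$$\Psi=rH(X),\qquad X=\log\frac r{R|a(\theta)|^{1/2}},\qquad\mathcal U=\{X>0\}.$$

By the chain rule, $\mathcal G\Psi/r$ is a combination of $H,H',H''$ with coefficients depending only on $\theta$. The coefficient of $H$ is $\mathcal Gr/r$. To find the others, replace $H$ by $e^{\lambda X}$ and apply (6) with exponent $1+\lambda$ and $\chi=|a|^{1/2}$. Since
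$$P_{1+\lambda}=P_1+2\lambda(\operatorname{Im}h)^2+\lambda^2(\operatorname{Re}h)^2,$$
we get
$$\mathcal G\Psi/r=\big((\operatorname{Im}g)^2+(\operatorname{Im}h)^2\big)H+2(\operatorname{Im}h)^2H'+(\operatorname{Re}h)^2H''.\tag{7}$$

The coefficient of $H$ is strictly positive: $\operatorname{Im}h=0$ only when $\cos2\theta=0$, and there $|\operatorname{Im}g|=\tan\omega$. The coefficient of $H''$ is also strictly positive.

Choose $x_0>0$ with $H_0''>0$ on $[0,x_0]$. For $0\le\delta X\le x_0$, all terms of (7) are nonnegative and the last has a positive lower bound. For $\delta X\ge x_0$, (7) is at least $cH_0(x_0)-C\delta^2$. Fix $\delta$ so small that this is positive.

Both weights therefore satisfy
$$0<\Psi\le Cr^q\quad\text{and}\quad\mathcal G\Psi\ge cr^q\qquad\text{on }\mathcal U,\tag{8}$$
with $c>0$ and $C$ independent of $R$.

Let $\Psi_+$ equal $\Psi$ on $\mathcal U$ and $0$ elsewhere, including at $r=0$. It is continuous, and
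$$|\Psi_+(\theta,r)-\Psi_+(\theta,r')|\le C(1+r+r')|r-r'|.\tag{9}$$

To iterate, we need a profile that is mostly flat.

**Lemma 6.** *For either weight and every sufficiently small $\varepsilon>0$, there are $\gamma>0$, a profile $\varphi$ as in Lemma 4, and a finite union $E\subset\mathbb T$ of disjoint closed intervals, all independent of $R$, with the following properties. We have $0\le\varphi\le1/2$ and $|\varphi'|\le\varepsilon$. The profile is affine near each interval of $E$. For all $(\theta,r)\in\mathcal U$,*
$$\frac1{2\pi}\int_E\Psi_+\big(\theta+\arctan\varphi',\ r|K|/\ell\big)\,\ell\,ds\ \ge\ \Psi(\theta,r)+2\gamma r^q.\tag{10}$$

*Proof.* By (5) and (8), for small $\varepsilon$ there is $\gamma>0$ with $T_{\varphi_\varepsilon}\Psi\ge\Psi+3\gamma r^q$ on $\mathcal U$.

Interpolate $\varphi_\varepsilon$ linearly on a uniform mesh of size $\tau$, and mollify at scale $\tau^2$. Call the result $\varphi$. Then $\|\varphi-\varphi_\varepsilon\|_{C^1}=O(\tau)$ and $\|\varphi''\|_\infty=O(1/\tau)$. Hence
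$$\|\varphi-\varphi_\varepsilon\|_{C^{1,1/4}}=O(\tau^{1/2}).$$
Let $E$ be the set of points at distance at least $2\tau^2$ from the nodes. Then $|\mathbb T\setminus E|=O(\tau)$.

By Lemma 4, for small $\tau$ inequality (10) holds with $\Psi$ in place of $\Psi_+$. Finally, $\Psi_+\ge\Psi$ at all points involved when $\varepsilon$ is small. ∎

We fix such data for each weight. For weight A we also require $\theta_0+2\varepsilon<\pi/2$.

## 5. Corrugating one face

Let $Q$ be a face of angle $\theta$ of an admissible domain $\Omega$. Let $S_N$ be the set of points of $Q$ within distance $N^{-1/2}$ of its relative boundary.

Choose $\eta_N,\tilde\eta_N\in C_c^\infty(\operatorname{int}Q)$ with values in $[0,1]$ and gradients $O(N^{1/2})$. We require $\tilde\eta_N=1$ on $Q\setminus S_N$, and $\eta_N=1$ near $\operatorname{supp}\tilde\eta_N$. Put
$$F_N(y)=N^{-1}\eta_N(y)\varphi(Ns),\qquad\Omega_N=\Omega\setminus\{(y,t):y\in Q,\ 0<t\le F_N(y)\}.$$

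For large $N$ we have $|\nabla F_N|\le2\varepsilon$, and $\Omega_N$ is admissible. It is the image of $\Omega$ under a diffeomorphism of $\mathbb R^n$ supported in any prescribed neighbourhood of $Q$. Let $G_N,k_N$ be the functions associated with $\Omega_N$.

**Lemma 7.** *As $N\to\infty$:*

*(i) $k_N\to k$ uniformly on compact subsets of $\partial\Omega\setminus Q$.*

*(ii) For every closed box $Q'\subset\operatorname{int}Q$,*
$$\int_{Q'}\big|\ell(Ns)\,k_N(y,F_N(y))-k(y)K(Ns)\big|^2\,dy\to0 .$$

*Proof.* Fix a small $t_0>0$. On $Q\times[0,t_0]$ write
$$G=t\,d(y)+t^2G_2(y,t),$$
with $d$ and $G_2$ smooth. Then $k=-ad$ on $Q$. On $\Omega_N$ define
$$\psi_N=\tilde\eta_N(y)\,d(y)\,\kappa(t/t_0),\qquad U_N=N^{-1}\psi_NZ(Ns,Nt),\qquad e_N=G_N-G-U_N,$$
where $\psi_N$ and $U_N$ are zero outside $Q\times[0,t_0]$. We claim that
$$\|\nabla e_N\|_{L^2(\Omega_N)}\le CN^{-3/4}.\tag{11}$$

*The equation for $e_N$.* Let $v\in H_0^1(\Omega_N)$, extended by zero. We have $L(G_N-G)=0$ in $\Omega_N$. Testing the equation for $Z(N\cdot)$ with $\psi_Nv$ therefore gives
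$$\int A\nabla e_N\cdot\nabla v=\int v\,A(\nabla Z)(N\cdot)\cdot\nabla\psi_N-N^{-1}\int Z(N\cdot)\,A\nabla\psi_N\cdot\nabla v .$$
By Hardy's inequality in $t$, the first term is bounded by
$$CN^{1/2}\,\|te^{-cNt}\|_{L^2(0,\infty)}\,\|\nabla v\|_2\le CN^{-1}\|\nabla v\|_2 .$$
Since $|S_N|=O(N^{-1/2})$, we have $\|\nabla\psi_N\|_2=O(N^{1/4})$. So the second term is bounded by $CN^{-3/4}\|\nabla v\|_2$.

*The boundary values of $e_N$.* On the graph of $F_N$ we have $e_N=-r_N$, where
$$r_N(y)=(1-\tilde\eta_N)\,d\,F_N+F_N^2\,G_2(y,F_N).$$
On the rest of $\partial\Omega_N$ we have $e_N=0$.

The function $r_N$ has compact support in $\operatorname{int}Q$. The quantity $N|r_N|+|\nabla r_N|$ is $O(1)$ on $S_N$ and $O(1/N)$ elsewhere. Hence
$$\|\nabla(r_N(y)\kappa(Nt))\|_2^2\le CN^{-1}\big(|S_N|+N^{-2}\big)\le CN^{-3/2}.$$
Now $e_N+r_N\kappa(Nt)\in H_0^1(\Omega_N)$. Taking its complex conjugate as $v$ and using coercivity proves (11).

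*Proof of (i).* We have $\|\nabla U_N\|_2=O(N^{-1/2})$, so $\|\nabla(G_N-G)\|_{L^2(\Omega_N)}\to0$. Near a compact subset of $\partial\Omega\setminus Q$, the two domains agree for large $N$, and $G_N-G$ has zero boundary values. Apply (2).

*Proof of (ii).* Rescale by setting $\tilde e(x)=Ne_N(x/N)$. Consider a layer of bounded height above the fixed graph $t=\varphi(s)$, over a bounded neighbourhood of $NQ'$. For large $N$ all cutoffs equal $1$ there. Consequently $L\tilde e=O(1/N)$, and the boundary values of $\tilde e$ are $O(1/N)$ in $C^2$.

Cover the graph over $NQ'$ by $O(N^{n-1})$ unit balls whose doubles have bounded overlap. Apply (2) in each ball, square, and sum. This gives
$$\int_{Q'}|\nabla e_N(y,F_N(y))|^2\,dy\le C\big(N\|\nabla e_N\|_2^2+N^{-2}\big)\le CN^{-1/2}.$$
On the same part of the boundary,
$$\nabla(G+U_N)=d(y)(\nabla W)(Ns,Nt)+O(1/N),$$
and $\ell\nu=(\varphi',-1)$ in the $(s,t)$-plane. Hence $\ell k_N=-adK+o(1)=kK+o(1)$ in $L^2(Q')$. ∎

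## 6. Iteration

Fix one of the two weights. Call a face $Q$ of angle $\theta_Q$ *active* if $(\theta_Q,|k(y)|)\in\mathcal U$ for all $y\in Q$. This property persists under small uniform changes of $k$.

For a finite nonempty family of disjoint active faces, put
$$J=\sum_Q\int_Q\Psi(\theta_Q,|k|)\,d\sigma,\qquad m=\sum_Q\int_Q|k|^q\,d\sigma .$$
By (8), $0<J\le Cm$.

**Lemma 8.** *By corrugating each face of the family once, one obtains an admissible domain and a new finite family of disjoint active faces with*
$$J_{\rm new}\ge J+\gamma m.\tag{12}$$
*The changes and the new faces can be confined to any neighbourhood of the old faces. Outside that neighbourhood, the change in $k$ can be made uniformly as small as desired. The boundary area grows by at most the total area of the old faces.*

*Proof.* Corrugate one face $Q$, and fix a closed box $Q'\subset\operatorname{int}Q$. Over the nondegenerate components of $\{y\in Q':Ns\in E\}$, the boundary of $\Omega_N$ consists of finitely many disjoint faces. Their angles are $\theta_Q+\arctan\varphi'$. The integral of $\Psi_+$ over them is
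$$\int_{Q'}\mathbf 1_E(Ns)\,\Psi_+\big(\theta_Q+\arctan\varphi'(Ns),\ |k_N|\big)\,\ell(Ns)\,dy .$$

By Lemma 7(ii) and (9), replacing $|k_N|$ by $|k(y)K(Ns)|/\ell(Ns)$ changes this integral by $o(1)$. Periodic averaging and (10) show that its limit is at least
$$\int_{Q'}\big(\Psi(\theta_Q,|k|)+2\gamma|k|^q\big)\,dy .$$

Take $Q'$ close to $Q$, and then $N$ large. On each new face, the set where $\Psi_+>0$ is relatively open. We may therefore pass to finitely many disjoint active subfaces, with arbitrarily small loss.

Treat the remaining old faces in turn. By Lemma 7(i), each step changes $k$ as little as we wish on all other faces, old or new, and outside the prescribed neighbourhood. There are finitely many steps, so the total loss can be kept below $\gamma m$. This proves (12). The area bound follows from $|\nabla F_N|\le1$. ∎

Under repeated application of Lemma 8, $J$ grows at least by the factor $1+\gamma/C$ each time. Hence $m\to\infty$.

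**Proposition 9.** *Let $\Omega$ be admissible. Let $D\subset B(0,1)$ be an open ball of radius $\varrho$, centred on $\{x_2=0\}$, and suppose that $\Omega$ coincides with $\{x_2>0\}$ near $\overline D$. Let $M,\delta>0$.*

*There is an admissible $\Omega'\subset\Omega$, the image of $\Omega$ under a diffeomorphism compactly supported in $D$, whose density $k'$ satisfies $|k'-k|<\delta$ on $\partial\Omega\setminus D$. It can be chosen to have either one of the following properties.*

*(A) For a prescribed $q\in[q_0,2]$, we have $\|k'\|_{L^q(\partial\Omega'\cap D)}>M$. In $D$, the domain $\Omega'$ is the region above a graph over $\{x_2=0\}$, with Lipschitz constant bounded in terms of $\omega$ and $q$.*

*(B) We have $\|k'\|_{L^1(\partial\Omega'\cap D)}>M$ and $\sigma(\partial\Omega'\cap D)\le C\varrho^{n-1}$, where $C$ depends only on $L$.*

*Proof.* In both cases we apply Lemma 8 finitely many times inside $D$. The $i$-th application is arranged to change $k$ by less than $2^{-i}\delta$ outside $D$.

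(A) Use weight A. Since $k$ does not vanish identically on any face, $D$ contains an active face of angle $0$. Iterate until $m>M^q$.

Only faces with $|\theta|<\theta_0$ are ever corrugated, and $|\nabla F_N|\le2\varepsilon$. So every inner normal of the new boundary makes an angle at most $\theta_0+2\varepsilon<\pi/2$ with the $x_2$-axis. On a corrugated face, $x_1=s\cos\theta-F_N\sin\theta+\text{const}$ is therefore strictly increasing in $s$. The boundary remains a graph, with Lipschitz constant at most $\tan(\theta_0+2\varepsilon)$.

(B) Let $\gamma$ be the constant for weight B, which does not depend on $R$. Choose $R$ so large that
$$\frac{M(1+1/\gamma)}{R\sqrt{\cos\omega}}\le\varrho^{n-1}.\tag{13}$$

First run the construction in (A) with $q=2$. The area in $D$ stays below $C\varrho^{n-1}$, while $m\to\infty$. So eventually there is a face on which $|k|>R$. Since $|a|\le1$, this face is active for weight B.

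Starting from this face, iterate with weight B. Let $J_i,m_i$, $i\ge0$, be the successive values, and note that $J_i\le m_i$. Stop at the first index $i_*$ with $m_{i_*}>M$. If $i_*\ge1$, then (12) gives
$$\gamma\sum_{i<i_*-1}m_i\le J_{i_*-1}\le M,\qquad\text{so}\qquad\sum_{i<i_*}m_i\le M(1+1/\gamma).$$
On active faces $|k|\ge R\sqrt{\cos\omega}$. Thus round $i$ adds area at most $m_i/(R\sqrt{\cos\omega})$. By (13), the total area added is at most $\varrho^{n-1}$. ∎

## 7. Proof of Theorems 1 and 2

For Theorem 1, use Proposition 9(A) with $q=q_0$. For Theorem 2, use Proposition 9(B) and put $q=1$. Let $p$ be the exponent dual to $q$.

### The domain

For $j\ge1$, let $D_j$ be the ball with centre $(4^{-j},0,\dots,0)$ and radius $4^{-j-1}$. The doubled balls $2D_j$ are disjoint. Choose $\zeta_j\in C_c^\infty(2D_j)$ equal to $1$ near $\overline{D_j}$.

Suppose $v$ solves $Lv=0$ in $(2D_j\setminus\overline{D_j})\cap\{x_2>0\}$, vanishes on the flat part of the boundary, and has $H^1$ norm at most $C_0$. By (2), there is a constant $C_j\ge1$, independent of $v$, such that
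$$|2A\nabla\zeta_j\cdot\nabla v+vL\zeta_j|\le C_j.\tag{14}$$
These constants are fixed before the domain is constructed.

Apply Proposition 9 successively in $D_1,D_2,\dots$. This gives domains $\Omega_0\supset\Omega_1\supset\cdots$ with associated functions $G_i,k_i$. Taking $M$ large and $\delta$ small at each stage, we arrange that
$$\|k_i\|_{L^q(\partial\Omega_i\cap D_j)}>j2^jC_j+1\qquad\text{for all }i\ge j .$$

Let $\Omega=\bigcap_i\Omega_i$. The diffeomorphisms used have disjoint supports shrinking to $0$. They therefore combine to a homeomorphism of $\mathbb R^n$ taking $\Omega_0$ onto $\Omega$. The boundary of $\Omega$ is smooth away from $0$, and $\Omega\subset\{x_2>0\}$.

In case (A), the boundary near $0$ is a uniform limit of graphs with a common Lipschitz bound, so $\Omega$ is Lipschitz. In case (B), the boundary has finite area.

Extend the $G_i$ by zero, and let $G$ be a weak limit in $H^1(\mathbb R^n)$ of a subsequence. Then $LG=\rho$ in $\Omega$, $G=0$ a.e. outside $\Omega$, and $\|G\|_{H^1}\le C_0$.

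Near any point of $\partial\Omega\setminus\{0\}$ the domains $\Omega_i$ are eventually equal. So $G$ is smooth up to the boundary there and vanishes on it. By (2), along the subsequence, $k_i\to k:=\nu\cdot A\nabla G$ locally uniformly on $\partial\Omega\setminus\{0\}$. Therefore
$$\|k\|_{L^q(\partial\Omega\cap D_j)}>j2^jC_j .\tag{15}$$
By (14), we also have $|L(\zeta_jG)|\le C_j$ in $\Omega$.

### The boundary function

By (15) and duality, there are $f_j\in C_c^\infty(\partial\Omega\cap D_j)$ with
$$\|f_j\|_{L^p}\le2^{-j},\qquad\Big|\int f_jk\,d\sigma\Big|\ge jC_j .$$
Put $f=\sum_jf_j$. Then $f\in L^p(\partial\Omega)$, and $f$ is continuous when $q=1$.

### Nonexistence of a solution

Suppose that $Lu=0$, $u\in L^1(\Omega)$, $u^*\in L^1(\partial\Omega)$, and $u\to f$ nontangentially a.e. This covers both theorems. In a Lipschitz domain, $u^*\in L^1(\partial\Omega)$ implies $u\in L^1(\Omega)$. In Theorem 2, a solution in $C(\overline\Omega)$ is bounded.

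Let $v=\zeta_jG$. Its support meets only the smooth part of $\partial\Omega$. On $\Omega^\tau=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>\tau\}$, for small $\tau>0$, Green's formula gives
$$\int_{\Omega^\tau}u\,Lv=\int_{\partial\Omega^\tau}\big(u\,\nu\cdot A\nabla v-v\,\nu\cdot A\nabla u\big)\,d\sigma .$$
We have $|v|\le C\tau$ on $\partial\Omega^\tau$. For $x$ in the relevant part of $\partial\Omega$, interior estimates give
$$\tau|\nabla u(x-\tau\nu)|\le C\sup_{B(x-\tau\nu,\,\tau/4)}|u-f(x)|.$$
For a.e. $x$, the right side is at most $2Cu^*(x)$ and tends to $0$ with $\tau$. By dominated convergence,
$$\int_\Omega u\,L(\zeta_jG)=\int_{\partial\Omega}f\zeta_jk\,d\sigma=\int_{\partial\Omega}f_jk\,d\sigma .$$
Hence $jC_j\le C_j\|u\|_{L^1(\Omega)}$ for every $j$, a contradiction.

### The maximum principle

In Theorem 1(b), $\Omega$ is Lipschitz, so $G\in H_0^1(\Omega)$. Extend $f_j$ to $\tilde f_j\in C_c^\infty(D_j)$. Let $u_j\in\tilde f_j+H_0^1(\Omega)$ be the variational solution of $Lu_j=0$. Since $A$ is symmetric, $\int A\nabla G\cdot\nabla u_j=0$. Therefore
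$$\int\rho u_j=\int\rho(u_j-\tilde f_j)=\int_\Omega A\nabla G\cdot\nabla\tilde f_j=\int_{\partial\Omega}f_jk\,d\sigma .$$
So $\sup_B|u_j|\to\infty$, while $\|f_j\|_\infty\to0$. This completes the proofs of Theorems 1 and 2. ∎

Corollary 3 follows from these theorems together with those of Lebesgue and Dahlberg.

**Remark.** The construction also shows that the Rellich inequality fails even modulo compact terms. For a Lipschitz domain, let $\mathcal V$ be the completion of $\{v\in C^\infty(\overline\Omega):v|_{\partial\Omega}=0\}$ in the norm
$$\big(\|Lv\|_{L^2(\Omega)}^2+\|\nu\cdot A\nabla v\|_{L^2(\partial\Omega)}^2\big)^{1/2}.$$
For real $L$, Rellich's inequality says that the form $\mathfrak r(v,w)=\int_\Omega Lv\,\overline{Lw}$ is coercive on $\mathcal V$. In the domain of Theorem 1, the normalised functions $v_j=\zeta_jG/\|\zeta_jG\|_{\mathcal V}$ are orthonormal, hence weakly null. By (14) and (15), $\mathfrak r(v_j,v_j)\to0$. So $\mathfrak r$ is not essentially coercive in the sense of [AC].
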